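\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\QZ}{\mathbb Q/\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\Tv}{T^{\mathrm v}_G}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Sym}{Sym}

\title{Periodicity and duality for the index of\\ $G$-transversally elliptic families}
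\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Bott periodicity theorem for transversally elliptic symbols on a representation $V$ of an arbitrary compact Lie group $G$. The group $\K^1_G(T^*_GV)$ vanishes, and the index map is injective on $\K^0_G(T^*_GV)$ with an explicit range. This was known for abelian groups. We deduce an integral topological formula for the $\K$-multiplicities of a $G$-transversally elliptic family, and a converse to Baldare's naturality theorem. Finally, we show that on every compact $G$-fibration the symbol class of a family is determined by its twisted indices. In particular, for a closed $G$-manifold $M$, Atiyah's group $\K_G^*(T^*_GM)$ embeds as a dense subgroup in the $\K$-homology of $C(M)\rtimes G$. The proofs use the noncommutative resolutions of \v Spenko and Van den Bergh.
\end{abstract}

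\tableofcontents

\section{Introduction}

The $\K$-theoretic proof of the Atiyah--Singer theorem \cite{AS1,AS4} has two steps. The index is unchanged by an embedding in a representation $V$, and Bott periodicity says that on $V$ it is an isomorphism. For operators which are only elliptic transversally to the orbits of a compact Lie group $G$, the first step is in Atiyah's lectures \cite{At}, and it was extended to families by Baldare \cite{Ba1}. The second step has been available only for abelian groups. In this paper we carry it out for all compact Lie groups, and then globalize it to arbitrary fibrations.

\medskip

Let $M\to B$ be a fibration with closed fibers, on which $G$ acts fiberwise. Let $\Tv M$ be the space of vertical covectors which vanish on the orbits. Baldare constructs an index map
$$\Ind^{M|B}:\K_G(\Tv M)\longrightarrow \KK(C^*G,C(B))=\prod_{\chi\in\hat G}\K(B),$$
whose components $m_a(\chi)\in\K(B)$ are the \emph{$\K$-multiplicities} of the symbol $a$. His naturality theorem \cite[Theorem 1.2]{Ba1} states that $\Ind^{M'|B}\circ j_!=\Ind^{M|B}$ for every $G$-embedding $j:M\hookrightarrow M'$ over $B$. This reduces the index problem to the fibration $B\times V\to B$, but does not solve it there. Baldare and Benameur \cite{BB} later proved the same reduction for foliations. They proposed a topological index in which Kasparov's Dirac element \cite{Ka16} takes the place of Bott periodicity. A cohomological formula for families, which does not see torsion in $\K(B)$, is given in \cite{Ba2}. For a single operator, formulas for the index and its multiplicities can be found in \cite{BV,PV,Ve,BKR}.

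The group $\K^*_G(T^*_GV)$ is understood when $G$ is abelian. Atiyah and Singer found generators \cite{At}, and De Concini, Procesi and Vergne \cite{DPV} proved that the index identifies it with a space of solutions of difference equations; see also Paradan \cite{Pa}. The reduction to a maximal torus in \cite{At,Ba1} computes indices, but does not determine this group for non-abelian $G$.

\medskip

Let $S=\C[V_\C]$. Denote by $\F_G(V)\subset\Z^{\hat G}$ the group generated by the multiplicity functions of those finitely generated graded $G$-equivariant $S$-modules in which every irreducible representation has finite multiplicity. Throughout, $B$ is a finite CW complex, for instance a compact manifold, and $G$ acts trivially on $B$ as in \cite{Ba1}.

\begin{thm}\label{thm:A}
Let $G$ be a compact Lie group and $V$ a real representation of $G$.
\begin{enumerate}
\item We have $\K^1_G(T^*_GV)=0$. The index is an isomorphism of $\K^0_G(T^*_GV)$ onto $\F_G(V)$, which is a free abelian group.
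\item We have $\K^i_G(B\times T^*_GV)\cong\K^i(B)\otimes\F_G(V)$, and $\Ind^{B\times V|B}$ is injective.
\item For every $G$-embedding $j:M\hookrightarrow B\times V$ over $B$ and every $a\in \K_G^i(\Tv M)$,
$$\Ind^{M|B}(a)=0\quad\Longleftrightarrow\quad j_!(a)=0 .$$
\end{enumerate}
\end{thm}

The proof gives a formula for $m_a(\chi)$ in $\K(B)$, torsion included, which uses only polynomial algebra and ordinary Bott periodicity (Theorem \ref{thm:formula}). For connected $G$, we also show that $\F_G(V)$ is exactly the anti-invariant part of the De Concini--Procesi--Vergne space of a maximal torus (Theorem \ref{thm:range}).

On a general fibration the index alone cannot determine the symbol, even if $G$ is trivial. The most one can ask is that the twisted indices do. For a map $X\to B$, let $M_X$ and $a_X$ denote the pull-backs of $M$ and $a$.

\begin{thm}\label{thm:B}
A class $a\in\K^i_G(\Tv M)$ is zero if and only if $\Ind^{M_X|X}(a_X\otimes\mathcal V)=0$ for every finite complex $X\to B$ and every $G$-vector bundle $\mathcal V$ on $M_X$.
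\end{thm}

This determines the kernel of $j_!$ for every embedding of compact fibrations (Corollary \ref{cor:kernel}). It also shows that Julg's map \cite{Ju82}
$$\K^i_G(T^*_GM)\longrightarrow\KK^i(C(M)\rtimes G,\C)$$
and its version for families are injective (Corollary \ref{cor:julg}). Julg's map need not be onto, since for a point it is $R(G)\subset\Z^{\hat G}$. We show that it is a limit of Poincar\'e duality isomorphisms and has dense range (Theorem \ref{thm:PD}). The index theorems and dualities of Kasparov \cite{Ka16,Ka22} are formulated with a different symbol algebra and with fields of Clifford algebras; we do not use them.

\medskip

Our main tool is a theorem of \v Spenko and Van den Bergh \cite{SVdB}: the algebra $(S\otimes\End E)^G$ has finite global dimension for suitable, arbitrarily large, representations $E$. It is relevant because $T^*_GV$ is the Kempf--Ness set of $V_\C$. We approximate symbols by polynomials, as Atiyah and Bott do in \cite{AB}, and then deform them along a finite resolution of the diagonal. For the related algebraic $\K$-theory of nilpotent cones, see \cite{AV}.

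The plan is the following. Section 2 computes the index of a graded polynomial symbol. Section 3 contains the periodicity theorem, the index formula and the description of the range. Section 4 treats general fibrations. The appendix derives from \cite{SVdB} the algebraic statement that we need.

\section{The index class of a graded complex}

\subsection{Some preliminary results}\label{sec:prelim}

A fibration is a locally trivial bundle whose fiber is a closed $G$-manifold $F$ and whose structure group consists of $G$-diffeomorphisms. By the Mostow--Palais theorem $F$ embeds in a representation, so a partition of unity embeds $M$ in some $B\times V$. All $\K$-groups have compact supports. Odd classes on a space $Y$ are regarded as even classes on $S^1\times Y$, the circle being added to the base.

We let $m_a(\chi)$ be the index of the family obtained by applying $\Hom_G(V_\chi,\cdot)$, where $V_\chi$ is the space of $\chi\in\hat G$. In \cite{Ba1} this class is attached to the dual of $\chi$.

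Let $V$ be a Euclidean representation of $G$. We assume $V\neq0$, all statements being trivial otherwise. Put $W=V_\C$ and $S=\C[W]$. The symbol of $-i\partial/\partial x_k$ is $\xi_k$, and we identify $T^*V$ with $W$ by $z=x-i\xi$. We write $\Kos(f)$ for the Koszul complex of the components of a vector-valued function $f$. We use the following properties of the index, from \cite[Lectures 3 and 4]{At}, \cite[Section 3]{Ba1} and \cite{AS1}.
\begin{itemize}
\item[(I1)] It is linear over $R(G)$ and $\K^*(B)$, and commutes with base change.
\item[(I2)] It satisfies excision, so that it is defined on invariant open subsets of fibrations, such as $B\times V$. It commutes with the maps $j_!$.
\item[(I3)] For a closed subgroup $H$ and a representation $N$ of $H$, the isomorphism $\K_H(T^*_HN)\cong\K_G(T^*_G(G\times_HN))$ preserves the multiplicity of the trivial representation.
\item[(I4)] The Bott class $[\Kos(z)]$ has index $1$.
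\end{itemize}

Put $Z=T^*_GV\subset W$. For $A\in\g$, the hermitian product $\langle Az,z\rangle$ equals $\pm2i\langle Ax,\xi\rangle$, so $Z$ is the zero set of the moment map of $W$. By the Kempf--Ness theorem \cite{KN,Sch}, a $G_\C$-orbit in $W$ is closed if and only if it meets $Z$. It then meets $Z$ in a single $G$-orbit, and the stabilizer of $z\in Z$ in $G_\C$ is $(G_z)_\C$.

Fix homogeneous generators $p_1,\dots,p_m$ of $S^G$, of degrees $d_k>0$. The map $p=(p_1,\dots,p_m)$ separates closed orbits, hence separates the $G$-orbits of $Z$. In particular $p$ does not vanish on $Z\setminus\{0\}$, and $p|_Z$ is proper by homogeneity.

\medskip

For a finite-dimensional unitary representation $E$ and a locally compact $G$-space $Y$, put
$$A_E(Y)=C_0(Y,\End E)^G .$$
Up to Morita equivalence, this $C^*$-algebra depends only on the set $L(E)\subset\hat G$ of constituents of $E$. For a compact pair $(Y,Y_0)$, the group $\K_0(A_E(Y\setminus Y_0))$ is described by bounded complexes of $G$-vector bundles on $Y$ which are exact on $Y_0$ and whose terms are summands of bundles $Y\times E^{\oplus k}$. By the Green--Julg theorem \cite{Ju81},
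\begin{equation}\label{eq:GJ}
\K^i_G(Y)=\varinjlim_E\K_i(A_E(Y)).
\end{equation}

A bounded complex of projective modules, not necessarily finitely generated, is \emph{perfect} if it is homotopy equivalent to a bounded complex of finitely generated projective modules. This property passes to cones, summands and extensions of scalars. A perfect complex over $A_E(Y)$ which is exact at each point of $Y_0$ has a class in $\K_0(A_E(Y\setminus Y_0))$. This class depends only on its homotopy type and is natural in $(Y,Y_0)$.

\subsection{The character formula}

A \emph{graded complex} is a bounded complex $C$ with terms $S\otimes F_i$, where the $F_i$ are finite-dimensional graded representations of $G$, and whose differential is $S$-linear, equivariant and preserves the grading. We also view $C$ as a complex of $G$-vector bundles on $W$. Let $f_C=\sum(-1)^i[F_i]\in R(G)[t^{\pm1}]$, where $t$ records the grading. With $\Sym_t=\sum_kt^k\Sym^kW^*$, the graded Euler characteristic of the homology of $C$ is $f_C\Sym_t$.

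\begin{prop}\label{prop:char}
Let $C$ be a graded complex which is exact at each point of $Z\setminus\{0\}$. Then each $\chi$ has finite multiplicity in the homology of $C$, and the class $[C]\in\K_G(Z)$ satisfies
$$m_{[C]}(\chi)=\sum_i(-1)^i\dim\Hom_G(V_\chi,H_i(C)).$$
\end{prop}

\begin{proof}
The grading does not come from an action on $V$, so we first double $V$. Let $(z_1,z_2)$ be the coordinates on $T^*(V\oplus V)=W\otimes\C^2$. By (I2), $[C]$ has the same index as $C(z_1)\otimes\Kos(z_2)$. The connected group $U(2)$ commutes with $G$ and preserves the moment map. It therefore acts trivially on $\K_G(T^*_G(V\oplus V))$, and $[C]$ has the same index as
$$\gamma=C(w_-)\otimes\kappa,\qquad\text{where }\ \kappa=\Kos(w_+),\quad w_\pm=(z_1\pm iz_2)/\sqrt2 .$$

Let $S^1$ act on $V\oplus V$ by $x_1+ix_2\mapsto t(x_1+ix_2)$. Linear functions of $w_\mp$ have weight $t^{\pm1}$. So $\gamma$ and $\kappa$ are $G\times S^1$-equivariant, the circle acting on $F_i$ through the grading. On functions, $e^{i\theta}$ acts by $e^{i\theta \mathcal D}$, where $\mathcal D$ is a first order operator with symbol
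$$h=\langle x_2,\xi_1\rangle-\langle x_1,\xi_2\rangle=\tfrac12\big(|w_-|^2-|w_+|^2\big).$$
The support of $\kappa$ meets $\{h\le0\}$ only at the origin, so $\kappa$ is $G\times S^1$-transversally elliptic. Scaling $w_-$ to $0$ gives, in $\K_{G\times S^1}(T^*_{G\times S^1}(V\oplus V))$,
$$[\gamma]=f_C\,[\kappa],\qquad [\Kos(w_-)\otimes\Kos(w_+)]=\lambda\,[\kappa],\qquad\text{where }\lambda=\sum_k(-t)^k{\textstyle\bigwedge^k}W^*.$$
By (I4), $\lambda\Ind(\kappa)=1$.

We claim that $\Ind(\kappa)=\Sym_t$. This is Atiyah's formula for the pushed $\bar\partial$-symbol \cite[Lecture 6]{At}; we check it in our conventions. The class of $\kappa$ is defined on $\{h\le0\}$. Extend it by zero over the sphere $(V\oplus V)\cup\{\infty\}$. Since $\{h\le0\}$ is closed and fiberwise conic, the class is represented by an invariant operator $P$ of order $1/2$ whose principal symbol $\sigma$ is invertible at all non-zero covectors with $h\le0$. By compactness, $c\,\sigma^*\sigma+h$ is positive definite on the cosphere bundle for large $c$. By G\aa rding's inequality, $cP^*P+\mathcal D$ is bounded below. Hence the weights of $S^1$ in $\ker P$ are bounded below, and the same holds for $\ker P^*$. So $\Ind(\kappa)$ is a Laurent series in $t$. On such series $\lambda$ is invertible with inverse $\Sym_t$, which proves the claim.

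The $G\times S^1$-index of $\gamma$ is therefore $f_C\Sym_t$. As $\gamma$ is $G$-transversally elliptic, the multiplicity of each $\chi$ in this index is a Laurent polynomial, whose value at $t=1$ is $m_{[C]}(\chi)$.

It remains to see that the homology has finite multiplicities. The set where $C$ is not exact is closed and $G_\C$-invariant, and its only possible closed orbit is $\{0\}$. So it lies in $p^{-1}(0)$, and a power of each $p_k$ kills $H_i(C)$. The finitely generated $S^G$-module $\Hom_G(V_\chi,H_i(C))$ is thus finite-dimensional.
\end{proof}

\section{The periodicity theorem}

\subsection{Windows}

For a representation $E$, let $\Lambda=(S\otimes\End E)^G$ be the algebra of equivariant polynomial maps $W\to\End E$. It is graded and finite over its central subalgebra $S^G$, and $\Lambda_0=\End_G(E)$ is semisimple. The functor $\Phi=\Hom_G(E,\cdot)$, from equivariant $S$-modules to right $\Lambda$-modules, is exact. It restricts to an equivalence between summands of finite sums of $S\otimes E$ and finitely generated projective $\Lambda$-modules.

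\begin{defi}
We call $E$ a \emph{window} for $(G,V)$ if $\Tor^\Lambda_i(\Lambda_0,\Lambda_0)=0$ for large $i$.
\end{defi}

By Morita equivalence this depends only on $L(E)$. By Proposition \ref{prop:windows}, every finite subset of $\hat G$ is contained in $L(E)$ for some window $E$.

Fix a window and put $L=L(E)$. We may take $E=\bigoplus_{\chi\in L}V_\chi$, so that $\Lambda_0=\bigoplus_{\chi\in L}\C e_\chi$. The minimal graded projective bimodule resolution $\Delta\to\Lambda$ has terms
$$\Delta_i=\Lambda\otimes_{\Lambda_0}N_i\otimes_{\Lambda_0}\Lambda,\qquad N_i=\Tor_i^\Lambda(\Lambda_0,\Lambda_0).$$
It is bounded, and each $N_i$ is finite-dimensional. The complex $\C e_\chi\otimes_\Lambda\Delta$ is a finite graded projective resolution of the simple right module $\C e_\chi$. It equals $\Phi(C_\chi)$ for a graded complex $C_\chi$ whose representations $F_i$ have all their constituents in $L$.

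Each $p_k$ kills $\C e_\chi$, so it is null-homotopic on $\Phi(C_\chi)$ and hence on $C_\chi$. Thus $C_\chi$ is exact on $Z\setminus\{0\}$ and defines a class
$$\beta_\chi\in\K_0(A_E(Z)).$$
Since $\Phi$ is exact, Proposition \ref{prop:char} gives
\begin{equation}\label{eq:dual}
m_{\beta_\chi}(\chi')=\delta_{\chi\chi'}\qquad(\chi,\chi'\in L).
\end{equation}

\subsection{Polynomial symbols}

Let $Y$ be the closed unit ball of $\C^m$. Put $D=Z\cap p^{-1}(Y)$ and $\partial D=Z\cap p^{-1}(\partial Y)$. The function $|p|$ increases strictly along each ray of $Z$. So $D$ is compact and star-shaped, and the inclusion $D\setminus\partial D\subset Z$ induces isomorphisms on all the $\K$-groups considered here. Let $\mathbf b=[\Kos(y)]\in\K(Y,\partial Y)$ be the Bott class, and let $\cC=C(B\times Y)$. Tensor products with $S$ or $\Lambda$ are algebraic.

\begin{defi}
A \emph{polynomial symbol} over $B$ consists of $G$-vector bundles $P_0,P_1$ on $B$ and linear maps
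$$s(b,y,z):P_{1,b}\to P_{0,b},\qquad (b,y,z)\in B\times Y\times W,$$
with the following properties. The map $s$ is continuous in $(b,y)$, and it is equivariant and polynomial of bounded degree in $z$. Moreover $s(b,p(z),z)$ is invertible for $z\in\partial D$. We denote by $[s]\in\K_G(B\times Z)$ the class of the complex $s(b,p(z),z)$ on $B\times(D,\partial D)$.
\end{defi}

\begin{lem}\label{lem:approx}
Every class in $\K_0(A_E(B\times Z))$ is represented by a polynomial symbol such that the fibers of $P_0$ and $P_1$ have all their constituents in $L(E)$.
\end{lem}

\begin{proof}
As $D$ is star-shaped, the class is represented by a morphism on $B\times D$, invertible on $B\times\partial D$, between two such bundles pulled back from $B$. Invertibility on $B\times\partial D$ is an open condition. So it suffices to show that the homomorphism
$$\cC\otimes\Lambda\to A_E(B\times D),\qquad \varphi\otimes\ell\mapsto\varphi(b,p(z))\ell(z),$$
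has dense range.

Let $z\in D$. An element of $(\End E)^{G_z}$ is fixed by the stabilizer of $z$ in $G_\C$, so it defines an equivariant regular map on the orbit $G_\C z$. This orbit is closed and $G_\C$ is reductive, so the map extends to an element of $\Lambda$. Hence any element of $A_E(B\times D)$ is within $\varepsilon$ of some element of $\Lambda$ near each orbit. Since $p$ embeds $B\times D/G$ in $B\times Y$, a partition of unity concludes the proof.
\end{proof}

To a polynomial symbol we attach the complex of equivariant $\cC\otimes S$-modules
$$\mathcal K_s=\Kos(y-p)\otimes_{\cC\otimes S}\big[\,\Gamma(P_1)\otimes S\xrightarrow{\ s\ }\Gamma(P_0)\otimes S\,\big],$$
where $\Gamma$ denotes continuous sections over $B\times Y$. Put $Q_\chi=\Hom_G(V_\chi,\mathcal K_s)$.

\begin{lem}\label{lem:perfect}
For every $\chi\in\hat G$, the complex $Q_\chi$ is perfect over $\cC$, and it is exact at each point of $B\times\partial Y$.
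\end{lem}

\begin{proof}
Let $R$ be the polynomial ring in $m$ variables, acting on $S$ through $p$ and on $\cC$ through $y$. Each $R$-module $N=\Hom_G(V_\chi,S\otimes V_{\chi'})$ is finitely generated, so it has a finite resolution by finitely generated projective $R$-modules. The Koszul complex of $y-p$ on $\cC\otimes N$ is a bounded complex of free $\cC$-modules which computes $\cC\otimes^{\mathbb L}_RN$. It is therefore perfect. The complex $Q_\chi$ is the cone of a map between summands of finite sums of such complexes, so it is perfect too.

Fix $(b,y)\in B\times\partial Y$. The set of points of $W$ where $\mathcal K_s(b,y)$ is not exact is closed and $G_\C$-invariant. If it is not empty, it contains a closed orbit, and hence a point $z\in Z$. The Koszul factor forces $p(z)=y$. Then $z\in\partial D$ and $s(b,y,z)$ is invertible, which is a contradiction. So $\mathcal K_s(b,y)$ is an exact complex of $S$-modules, and its isotypic parts are exact.
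\end{proof}

By ordinary Bott periodicity, there is a unique class $\eta_\chi(s)\in\K(B)$ with
\begin{equation}\label{eq:eta}
[Q_\chi]=\eta_\chi(s)\times\mathbf b\quad\text{in }\K(B\times Y,B\times\partial Y).
\end{equation}

\subsection{Periodicity in a window}

\begin{thm}\label{thm:window}
Let $E$ be a window for $(G,V)$ and $L=L(E)$. The map
$$\K_i(A_E(B\times Z))\longrightarrow\K^i(B)^L,\qquad a\longmapsto(m_a(\chi))_{\chi\in L},$$
is an isomorphism, with inverse $(\eta_\chi)\mapsto\sum_\chi\eta_\chi\times\beta_\chi$.
\end{thm}

\begin{proof}
Replacing $B$ by $S^1\times B$, we may assume $i=0$. By (I1) and \eqref{eq:dual}, the second map is a right inverse of the first, so it suffices to show that it is onto. Let $s$ be as in Lemma \ref{lem:approx}. We prove that
\begin{equation}\label{eq:expand}
[s]=\sum_{\chi\in L}\eta_\chi(s)\times\beta_\chi\quad\text{in }\K_0(A_E(B\times Z)).
\end{equation}

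Put $\Omega=B\times Y\times D$ and $\partial\Omega=B\times(\partial Y\times D\cup Y\times\partial D)$. Consider the bounded complex of finitely generated projective $\cC\otimes\Lambda$-modules
$$Q=\Phi(\mathcal K_s)=\bigoplus_{\chi\in L}Q_\chi .$$
Extend scalars along $\cC\otimes\Lambda\to A_E(\Omega)$, $\varphi\otimes\ell\mapsto\varphi(b,y)\ell(z)$. We obtain the complex of bundles $\Kos(y-p(z))\otimes s(b,y,z)$, which is exact on $\partial\Omega$. We compute its class $[Q]\in\K_0(A_E(\Omega\setminus\partial\Omega))$ in two ways.

\smallskip
\emph{First computation.} Deform $s(b,y,z)$ linearly to $s(b,p(z),z)$. This changes nothing on the support $\{y=p(z)\}$ of the Koszul factor. Then deform that factor through $\Kos(y-up(z))$, for $0\le u\le1$. If $z\in\partial D$, the second factor is exact. If $z\notin\partial D$ and $y\in\partial Y$, the first factor is exact. Hence $[Q]=\mathbf b\times[s]$.

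\smallskip
\emph{Second computation.} Let $Q[u]=Q\otimes\C[u]$, and let $\ell\in\Lambda_k$ act on it by $q\mapsto u^kq\ell$. For this action, form the total complex
$$Q'=Q[u]\otimes_\Lambda\Delta .$$
It is a bounded complex of projective $\cC[u]\otimes\Lambda$-modules, with $\Lambda$ acting on the right of $\Delta$. It is an iterated cone of the finitely many complexes
$$Q[u]\otimes_{\Lambda_0}N_i\otimes_{\Lambda_0}\Lambda ,$$
each of which is a finite sum of complexes $Q_\chi[u]\otimes e_{\chi'}\Lambda$. By Lemma \ref{lem:perfect}, $Q'$ is perfect, and it becomes contractible when specialized at a point of $B\times\partial Y$.

We claim that, after extending scalars to $A_E([0,1]\times\Omega)$, the complex $Q'$ is exact on $[0,1]\times\partial\Omega$. Only the points with $z\in\partial D$ and $|y|<1$ remain to be treated. Left and right multiplication by $p_k$ on $\Delta$ are homotopic as bimodule maps, because they lift the same endomorphism of $\Lambda$. On $Q$, multiplication by $p_k$ is $\cC\otimes\Lambda$-linearly homotopic to multiplication by $y_k$. So the central element $p_k(z)-u^{d_k}y_k$ is null-homotopic on $Q'$. At the points in question,
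$$|p(z)|=1>|(u^{d_1}y_1,\dots,u^{d_m}y_m)|,$$
so one of these elements is a non-zero scalar. This proves the claim.

The specializations of $Q'$ at $u=0$ and $u=1$ therefore have the same class. At $u=1$ we get $Q\otimes_\Lambda\Delta$, which is homotopy equivalent to $Q$. At $u=0$, the algebra $\Lambda$ acts on $Q$ through $\Lambda_0$, and we get
$$Q\otimes_{\Lambda_0}(\Lambda_0\otimes_\Lambda\Delta)=\bigoplus_{\chi\in L}Q_\chi\otimes\Phi(C_\chi).$$
Hence $[Q]=\sum_\chi[Q_\chi]\times\beta_\chi=\mathbf b\times\sum_\chi\eta_\chi(s)\times\beta_\chi$.

Multiplication by $\mathbf b$ is an isomorphism, so \eqref{eq:expand} follows.
\end{proof}

\subsection{The index theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose windows $E_n$ such that the sets $L_n=L(E_n)$ increase and exhaust $\hat G$. For $\chi\in L_n\setminus L_{n-1}$, let $b_\chi$ be the class $\beta_\chi$ of the window $E_n$. By \eqref{eq:dual}, the matrix $(m_{b_\chi}(\chi'))_{\chi,\chi'\in L_n}$ is unitriangular. By Theorem \ref{thm:window}, $\K_*(A_{E_n}(B\times Z))$ is then the free $\K^*(B)$-module on $(b_\chi)_{\chi\in L_n}$, and the index is injective on it. Passing to the limit in \eqref{eq:GJ}, we get
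$$\K^*_G(B\times Z)=\bigoplus_{\chi\in\hat G}\K^*(B)\,b_\chi ,$$
and the index is injective on this group.

By Proposition \ref{prop:char}, the index of $b_\chi$ lies in $\F_G(V)$. Conversely, let $N$ be a finitely generated graded equivariant $S$-module with finite multiplicities. Its generators lie in finitely many isotypic components, which are finite-dimensional. So a power of each $p_k$ kills $N$. The minimal free resolution of $N$ is thus a graded complex which is exact on $Z\setminus\{0\}$, and its index is the multiplicity function of $N$. This proves (1) and (2). Assertion (3) follows from (2) and (I2).
\end{proof}

\begin{thm}\label{thm:formula}
Let $j:M\hookrightarrow B\times V$ be a $G$-embedding over $B$ and let $a\in\K_G(\Tv M)$. Then $j_!(a)=[s]$ for some polynomial symbol $s$. For every such $s$ and every $\chi\in\hat G$, the $\K$-multiplicity $m_a(\chi)\in \K(B)$ is determined by
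$$m_a(\chi)\times\mathbf b=\big[\Hom_G(V_\chi,\mathcal K_s)\big]\quad\text{in }\K(B\times Y,B\times\partial Y).$$
\end{thm}

\begin{proof}
The existence of $s$ follows from \eqref{eq:GJ} and Lemma \ref{lem:approx}. Choose a window containing $\chi$ and the constituents of $P_0$ and $P_1$. By (I2), \eqref{eq:expand} and \eqref{eq:dual}, we have $m_a(\chi)=m_{[s]}(\chi)=\eta_\chi(s)$. Now use \eqref{eq:eta}.
\end{proof}

\subsection{The range of the index map}

By Theorem \ref{thm:A} and excision, the indices of all $G$-transversally elliptic families over $B$ form the union of the groups $\K(B)\otimes\F_G(V)$. We now describe $\F_G(V)$ more concretely. Call $f\in R(G)[t^{\pm1}]$ \emph{admissible} if the multiplicity of each $\chi$ in $f\Sym_t$ is a Laurent polynomial.

\begin{lem}\label{lem:pure}
The group $\F_G(V)$ consists of the functions $(f\Sym_t)|_{t=1}$ with $f$ admissible. If $\theta\in\Z^{\hat G}$ and $n\theta\in\F_G(V)$ for some $n\geq1$, then $\theta\in\F_G(V)$.
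\end{lem}

\begin{proof}
Free resolutions show that the elements of $\F_G(V)$ have this form. Conversely, let $f$ be admissible. Choose a window such that $L$ contains all representations occurring in $f$. Let $n_\chi(t)$ be the multiplicity of $\chi$ in $f\Sym_t$, and put $g=f-\sum_{\chi\in L}n_\chi(t)f_{C_\chi}$. Only elements of $L$ occur in $g$, and none of them occurs in $g\Sym_t$. Looking at the term of lowest degree in $t$, we get $g=0$. So $(f\Sym_t)|_{t=1}=\sum_{\chi\in L}n_\chi(1)\Ind(\beta_\chi)$ lies in $\F_G(V)$.

If $n\theta\in\F_G(V)$, Theorem \ref{thm:window} gives $n\theta=\sum_{\chi\in L}n\theta(\chi)\Ind(\beta_\chi)$ for a large window. We may divide this equality by $n$.
\end{proof}

Assume now that $G$ is connected. Let $T$ be a maximal torus, $\mathfrak W$ the Weyl group and $\rho$ the half-sum of the positive roots. Write $V=V^T\oplus\bigoplus_{\alpha\in \mathcal X}\C_\alpha$ as a real representation of $T$, where $\mathcal X$ is a list of non-zero weights. We view $\theta\in\Z^{\hat G}$ as a function on the dominant weights. We extend it to the weight lattice by
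$$\tilde\theta(w(\mu+\rho)-\rho)=\det(w)\,\theta(\mu)\qquad(\mu\text{ dominant},\ w\in\mathfrak W),$$
and by zero elsewhere. Put $\nabla_\alpha\varphi(\nu)=\varphi(\nu)-\varphi(\nu-\alpha)$.

\begin{thm}\label{thm:range}
Let $G$ be connected. A function $\theta\in\Z^{\hat G}$ is the index of a (unique) class in $\K_G(T_G^*V)$ if and only if, for every subspace $\mathfrak r$ spanned by a sublist of $\mathcal X$, the function $\big(\prod_{\alpha\in \mathcal X\setminus\mathfrak r}\nabla_\alpha\big)\tilde\theta$ is supported on finitely many translates of $\mathfrak r$.
\end{thm}

\begin{proof}
By the main theorem of \cite{DPV}, in the form of \cite[Theorem 1.1]{Pa}, these support conditions describe the range of the index on $\K_T(T^*_TV)$. This range is $\F_T(V)$ by Theorem \ref{thm:A}. So we must show that $\theta\in\F_G(V)$ if and only if $\tilde\theta\in\F_T(V)$.

Suppose that $\theta$ comes from an admissible $f$. By Weyl's character formula, $f|_T\prod_{\alpha>0}(1-e^{-\alpha})$ is admissible for $T$ and gives $\tilde\theta$. Here the product runs over the positive roots.

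For the converse, define
$$(\mathrm{Hol}\,\varphi)(\mu)=\sum_{w\in\mathfrak W}\det(w)\,\varphi(w(\mu+\rho)-\rho).$$
On finitely supported functions, this is holomorphic induction $R(T)\to R(G)$, which is $R(G)$-linear. So if $\tilde\theta$ comes from an $f$ admissible for $T$, then $\mathrm{Hol}\,f$ is admissible for $G$ and gives $\mathrm{Hol}\,\tilde\theta=|\mathfrak W|\,\theta$. By Lemma \ref{lem:pure}, $\theta\in\F_G(V)$.
\end{proof}

\section{Duality on a general fibration}

Let $M\to B$ be a fibration with fiber $F$. We call $E$ a \emph{window for $F$} if, for every $x\in F$, its restriction to $G_x$ is a window for the slice representation at $x$. Embedding $F$ in a representation, we see from Proposition \ref{prop:windows} that every finite subset of $\hat G$ is contained in $L(E)$ for some window $E$ for $F$.

\subsection{The index pairing}

In this subsection $B$ is a closed spin$^c$ manifold of dimension $n$, and $E$ is a window for $F$.

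To detect torsion we use coefficients in $\QZ$. Let $X_q$ be the Moore space $S^1\cup_qD^2$ with its base point removed, and put
$$\K_*(A;\QZ)=\varinjlim_q\K_*(A\otimes C_0(X_q)),$$
where the integers $q$ are ordered by divisibility. The ring $\hat\Z=\End(\QZ)$ is faithfully flat over $\Z$. For an invariant open set $U\subset M$, define
$$h_i(U)=\K_i(A_E(\Tv U))\otimes\hat\Z,\qquad k_i(U)=\varinjlim_{J}\Hom\big(\K_{i+n}(A_{E^*}(J);\QZ),\QZ\big),$$
where $J$ runs over the compact invariant subsets of $U$.

A class $a\in\K_i(A_E(\Tv U))$ comes from an open set contained in some $J$. Let $c\in\K_{i+n}(A_{E^*}(J)\otimes C_0(X_q))$. The product of the images of $a$ and $c$ in equivariant $\K$-theory, extended by zero, is a class $ac\in\K_G^n(\Tv M\times X_q)$. We set
$$\langle a,c\rangle=\int_Bm_{ac}(\mathbf 1)\in\K^0(X_q)\subset\QZ .$$
Here $\mathbf 1$ is the trivial representation, and $\int_B$ is the Gysin map of the spin$^c$ structure. By (I1), this is compatible with the limit over $q$. We obtain $\hat\Z$-linear maps $\psi_U:h_i(U)\to k_i(U)$, natural for inclusions.

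\begin{prop}\label{prop:duality}
The map $\psi_U$ is an isomorphism for every invariant open set $U\subset M$.
\end{prop}

\begin{proof}
Let $\mathcal U$ be the family of invariant open sets for which $\psi_U$ is an isomorphism in both degrees.

\smallskip
\emph{Step 1: tubes.} A \emph{tube} is an open set isomorphic over $B$ to $O\times(G\times_HN)$, where $O\cong\R^n$ is open in $B$, and $H$ and $N$ are the stabilizer and the slice of a point of $F$. Let $U$ be a tube and $L=L(E|_H)$. Since $T^*_G(G\times_HN)=G\times_HT^*_HN$, we have
$$A_E(\Tv U)=C_0(O)\otimes C_0(T^*_HN,\End E)^H .$$
By Theorem \ref{thm:window}, its $\K$-theory is concentrated in degree $n$. It is free on the classes $\tau\times\beta_\chi$, $\chi\in L$, where $\tau$ generates $\K^n(O)$.

The compact sets $J=(\text{ball})\times(G\times_H\text{ball})$ are cofinal. For these, $A_{E^*}(J)$ is homotopy equivalent to $\End_H(E^*)$. Its $\K$-theory with coefficients is thus $\bigoplus_{\chi\in L}[V_\chi^*]\otimes\QZ$, in degree $0$. By (I1)--(I3) and \eqref{eq:dual},
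$$\langle\tau\times\beta_\chi,[V_{\chi'}^*]\otimes r\rangle=\pm\delta_{\chi\chi'}\,r\qquad(r\in\QZ).$$
So $U\in\mathcal U$.

\smallskip
\emph{Step 2: gluing.} Both $h$ and $k$ commute with increasing unions. Let $U=U_1\cup U_2$. The ideals $A_E(\Tv U_l)$ give a Mayer--Vietoris sequence for $h$, with boundary map $\partial$. For compact invariant $J_l\subset U_l$, the algebra $A_{E^*}(J_1\cup J_2)$ is a pull-back along surjections, so it has a Mayer--Vietoris sequence, with boundary map $\delta$. The functor $\Hom(\cdot,\QZ)$ and direct limits are exact. The sets $J_1\cup J_2$ and $J_1\cap J_2$ are cofinal in $U$ and $U_1\cap U_2$. We thus get a Mayer--Vietoris sequence for $k$.

To compare the boundary maps, choose an invariant continuous function $\varphi:U\to[0,1]$ equal to $0$ near $U\setminus U_2$ and to $1$ near $U\setminus U_1$. Let $\epsilon$ be the odd class of $\exp(2\pi i\varphi)$, relative to the complement of $\{0<\varphi<1\}$. Given $a$ carried by $J$, take
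$$J_1=J\cap\overline{\{\varphi<1\}},\qquad J_2=J\cap\overline{\{\varphi>0\}}.$$
Up to sign, both $\partial$ and $\delta$ are multiplication by $\epsilon$ followed by extension by zero. So $\langle\partial a,c\rangle=\pm\langle a,\delta c\rangle$, both sides being computed from the product $a\epsilon c$. By the five lemma, $U\in\mathcal U$ as soon as $U_1$, $U_2$ and $U_1\cap U_2$ are in $\mathcal U$.

Consequently, if a subfamily of $\mathcal U$ is closed under finite intersections, then every union of its members is in $\mathcal U$.

\smallskip
\emph{Step 3: induction on the stabilizer.} Call an invariant open set \emph{good} if all its invariant open subsets are in $\mathcal U$. By Step 2, a union of good sets is good. It therefore suffices to show that every tube $\mathcal T=O\times(G\times_HN)$ is good. Closed subgroups of $G$ satisfy the descending chain condition, so we may assume this for the proper subgroups of $H$.

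Write $N=N^H\oplus N'$ and $\mathcal T_0=O\times(G\times_HN^H)$. The stabilizers in $\mathcal T\setminus\mathcal T_0$ are conjugate to proper subgroups of $H$, so this set is good. Let $U\subset\mathcal T$ be open and invariant. Consider the subsets of $U$ of the form
$$O'\times\big(G\times_H(O''\times O''')\big),$$
where $O'\subset O\cong\R^n$ and $O''\subset N^H$ are open boxes, and $O'''\subset N'$ is an open ball centered at $0$. They are tubes or empty, and their family is closed under finite intersections. So their union $U'$ is in $\mathcal U$. It contains $U\cap\mathcal T_0$, whence $U=U'\cup(U\setminus\mathcal T_0)$. As $U\setminus\mathcal T_0$ and $U'\setminus\mathcal T_0$ are in $\mathcal U$, Step 2 gives $U\in\mathcal U$.
\end{proof}

\subsection{Twisted indices determine the symbol}

We return to a finite complex $B$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
The condition is clearly necessary. Assume that it holds. Embed $B$ in a Euclidean space. The double of a compact smooth regular neighborhood of $B$ is a closed stably parallelizable manifold which retracts onto $B$. Pulling back along this retraction is injective on symbol classes and preserves the hypothesis. So we may assume that $B$ is a closed spin$^c$ manifold.

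By \eqref{eq:GJ}, $a$ comes from a class $a'\in\K_i(A_E(\Tv M))$ for some window $E$ for $F$. Apply the hypothesis to the products of $B\times S^1$ with Moore spaces. It shows that $\langle a',c\rangle=0$ for all $c$. By Proposition \ref{prop:duality}, $a'\otimes1=0$ in $h_i(M)$. Hence $a'=0$ by faithful flatness.
\end{proof}

\begin{cor}\label{cor:kernel}
Let $j:M\hookrightarrow M'$ be a $G$-embedding of compact fibrations over $B$. Then $j_!(a)=0$ if and only if $\Ind^{M_X|X}(a_X\otimes j^*\mathcal V)=0$ for every finite complex $X\to B$ and every $G$-vector bundle $\mathcal V$ on $M'_X$. In particular, $j_!$ is injective if $M$ is an equivariant retract of $M'$ over $B$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:B} to $M'$. Then use (I2) and the identity $j_!(a_X)\otimes\mathcal V=j_!(a_X\otimes j^*\mathcal V)$. If $M$ is a retract, every $G$-vector bundle on $M_X$ is of the form $j^*\mathcal V$, and Theorem \ref{thm:B} applies to $M$.
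\end{proof}

A family $P$ of order $0$ commutes with $C(M)$ modulo compact operators. So the Kasparov cycle of \cite{Ba1} is a $C(B)$-linear cycle over $C(M)\rtimes G$, as in \cite{Ju82}. It defines a class $[P]$ in the group $\mathcal R\KK$ of \cite{Ka88}.

\begin{cor}\label{cor:julg}
The map $\K^i_G(\Tv M)\to\mathcal R\KK^i(B;C(M)\rtimes G,C(B))$, $[\sigma(P)]\mapsto[P]$, is injective.
\end{cor}

\begin{proof}
Let $a=[\sigma(P)]$. If $[P]=0$, then its pull-back $[P_X]$ vanishes for every $X\to B$. A $G$-vector bundle $\mathcal V$ on $M_X$ is the range of an invariant projection $e$ in some $M_X\times E$, and it defines a class in $\K_0(C(M_X)\rtimes G)$. The Kasparov product of this class with $[P_X]$ is represented by $e(P_X\otimes1)e$ acting on invariant sections. It is therefore $m_{a_X\otimes\mathcal V}(\mathbf 1)$. Replacing $\mathcal V$ by $\mathcal V\otimes V_\chi^*$ gives the other multiplicities. They all vanish, so $a=0$ by Theorem \ref{thm:B}.
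\end{proof}

Finally we describe the range of this map when $B$ is a point. Put $\K^i(A)=\KK^i(A,\C)$. The algebras $A_{E^*}(M)$ are corners of the stabilization of $C(M)\rtimes G$, and their union is dense.

\begin{thm}\label{thm:PD}
Let $M$ be a closed $G$-manifold. For every window $E$ for $M$, the composition
$$\K_i(A_E(T^*_GM))\to\K^i_G(T^*_GM)\to\K^i(C(M)\rtimes G)\to\K^i(A_{E^*}(M))$$
is an isomorphism. Moreover $\K^i(C(M)\rtimes G)=\varprojlim_E\K^i(A_{E^*}(M))$, and $\K^i_G(T^*_GM)$ is a dense subgroup of this limit of discrete groups.
\end{thm}

\begin{proof}
Since $M$ is a finite $G$-CW complex, the nuclear algebra $A=A_{E^*}(M)$ has a finite composition series whose subquotients are of the form $C_0(\R^l)\otimes\End_H(E^*)$. The map
$$\K^i(A)\otimes\hat\Z\to\Hom(\K_i(A;\QZ),\QZ)$$
given by the Kasparov product is an isomorphism for these subquotients, hence for $A$ by the five lemma. By the proof of Corollary \ref{cor:julg}, it identifies the composition in the statement, tensored with $\hat\Z$, with $\pm\psi_M$. The first assertion follows from Proposition \ref{prop:duality} and faithful flatness.

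In particular $\K^i_G(T_G^*M)$ maps onto each $\K^i(A_{E^*}(M))$. Along an exhausting sequence of windows, the transition maps of the inverse system are therefore onto, and the $\varprojlim^1$ term of Milnor's sequence vanishes. This gives the limit formula and the density. Injectivity is Corollary \ref{cor:julg}.
\end{proof}

\appendix
\section{Some results on algebras of covariants}

We use the following theorem. Its statement is unaffected by passing to the dual of $W$, because $W=V_\C$ is self-dual.

\begin{thm}[{\cite[Theorem 1.5.1]{SVdB}}]\label{thm:SVdB}
Let $G$ be connected, and let $\alpha_1,\dots,\alpha_d$ be the weights of $W$. Put $\Sigma=\{\sum c_i\alpha_i:-1<c_i\le0\}$. Let $\Pi$ be a $\mathfrak W$-invariant bounded closed convex subset of the real span of the weight lattice. Let $E$ be the sum of the irreducible representations whose highest weight lies in $-\rho+\Sigma+\Pi$. Then $(S\otimes\End E)^G$ has finite global dimension.
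\end{thm}

Reductions of the following kind, to the identity component and to slices, also appear in \cite{SVdB}. We give the proof for completeness.

\begin{prop}\label{prop:windows}
Let $G$ be a compact Lie group, $V$ a Euclidean representation and $L_0\subset\hat G$ a finite set. There is a representation $E$ with $L_0\subset L(E)$ which is a window for $(G_v,N)$, for every $v\in V$ and every $G_v$-invariant subspace $N\subset(\g\cdot v)^\perp$. In particular, taking $v=0$, it is a window for $(G,V)$.
\end{prop}

\begin{proof}
Apply Theorem \ref{thm:SVdB} to the identity component $G^0$, taking for $\Pi$ a large ball for a $G$-invariant scalar product on $\g$. We obtain a finite subset of $\widehat{G^0}$ which is stable under conjugation by $G$ and contains the constituents of the restrictions of the elements of $L_0$. Let $E_1$ be the representation of $G$ induced from the sum of its elements. Then $L_0\subset L(E_1)$, and $\Lambda^0=(S\otimes\End E_1)^{G^0}$ has finite global dimension by Morita equivalence. Put $E=E_1\otimes\C[G/G^0]$. Then
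$$\Lambda=(S\otimes\End E)^G\cong\Lambda^0\rtimes(G/G^0)$$
has finite global dimension, since $G/G^0$ is finite and we work over $\C$.

Let $v\in V$ and $H=G_v$. Suppose first that $N=(\g\cdot v)^\perp$, and put $\Lambda'=(\C[N_\C]\otimes\End E)^H$. As $v\in Z$, its $G_\C$-orbit is closed with stabilizer $H_\C$. Let $\mathfrak m\subset S^G$ be the ideal of $v$, and let $\mathcal O$ be the local ring of $\C[N_\C]^H$ at the origin. By Luna's slice theorem \cite{Lu}, the map
$$G_\C\times_{H_\C}N_\C\to W,\qquad [g,w]\mapsto g(v+w),$$
is strongly \'etale on a saturated neighborhood of the zero section. Therefore $\mathcal O$ is flat over $S^G$, we have $\mathcal O/\mathfrak m\mathcal O=\C$, and $\mathcal O\otimes_{S^G}\Lambda$ is the localization $\Lambda'_{\mathrm{loc}}$ of $\Lambda'$ at the origin.

In particular, $\Lambda'_0$ is a module over $\Lambda'_{\mathrm{loc}}/\mathfrak m\Lambda'_{\mathrm{loc}}=\Lambda/\mathfrak m\Lambda$. Take a finite projective resolution of it over $\Lambda$ and tensor with $\mathcal O$. We get a finite projective resolution of $\Lambda_0'$ over $\Lambda'_{\mathrm{loc}}$. The groups $\Tor_i^{\Lambda'}(\Lambda'_0,\Lambda'_0)$ are killed by the invariants of positive degree, so they are unchanged by localization. Hence they vanish for large $i$.

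Finally, suppose $(\g\cdot v)^\perp=N\oplus N_1$. Grade $\Lambda'$ by the degree in the variables of $N_1$. The degree zero part of the bar complex computing $\Tor^{\Lambda'}(\Lambda'_0,\Lambda'_0)$ is the corresponding bar complex of $(\C[N_\C]\otimes\End E)^H$. So $E$ is a window for $(H,N)$ as well.
\end{proof}

\end{document}
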